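\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\car{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\Nn{\mathcal N}
\newcommand\Sloc{\Sigma_{\mathrm{loc}}}
\newcommand\Sac{\Sigma_{\mathrm{ac}}}

\begin{document}

\title[Spectral statistics characterize localization]{Spectral
  statistics characterize the localized regime of the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  In the localized regime, the eigenvalues of a random Schr\"odinger
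  operator behave like independent random variables. We prove a
  converse for the discrete Anderson model, in every dimension and at
  every disorder. Restrict the operator to a periodic cube of side $L$,
  and consider an interval of length $e^{-L^\xi}$, $0<\xi<1$, around an
  energy near which the density of states is bounded below. If this
  energy is in the localized regime, the mean number of pairs of
  eigenvalues in the interval is asymptotic to its Poisson value. At
  every other energy, mobility edges included, it is negligible
  compared to that value: the levels repel. We obtain
  \begin{itemize}
  \item a characterization of the localized regime by eigenvalue
    statistics alone,
  \item the density of subexponentially small level spacings, over the
    whole spectrum,
  \item an almost sure dichotomy for the size of avoided crossings.
  \end{itemize}
  In the absolutely continuous spectrum, repulsion already holds at
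  spacings $e^{-C\log^3L}$.
\end{abstract}

\setcounter{section}{-1}
\maketitle

\section{Introduction}
\label{sec:intro}
We begin with a sample result. On $\ell^2(\Z^d)$, let
\begin{equation*}
  H_\omega=-\Delta+V_\omega,\qquad (-\Delta u)(x)=\sum_{y\sim x}u(y),
  \qquad (V_\omega u)(x)=\omega_xu(x),
\end{equation*}
where the sum is over nearest neighbors and the $\omega_x$ are
independent with a common bounded, compactly supported density. Nothing
is assumed about the strength of the disorder. Let $\nu$ be the density
of states. Let $\Sloc$ be the localized regime, that is, the set of
energies at which the fractional moments of the Green function decay
exponentially (see section~\ref{sec:loc}). Write
$E_1\leq\dots\leq E_{|\Lambda|}$ for the eigenvalues of $H_\omega$ on a
cube $\Lambda$ of side $L$ with periodic boundary conditions.
\begin{Th}
  \label{th:intro}
  Fix $\xi\in(0,1)$ and set $\eps_L=e^{-L^\xi}$. Then
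  \begin{equation*}
    \lim_{L\to\infty}
    \frac{\E\,\#\{j;\ E_{j+1}-E_j\leq\eps_L\}}{\eps_L\,|\Lambda|^2}
    =\int_{\Sloc}\nu(E)^2\,dE .
  \end{equation*}
\end{Th}
\noindent For $|\Lambda|$ independent points with density $\nu$, the
limit would be $\int_\R\nu^2$. So the localized energies contribute
exactly what Poisson statistics predicts, and the other energies
contribute nothing.

Level statistics is a standard numerical test for the Anderson
transition: one declares an energy localized when the levels near it do
not repel \cite{SSSLS}. One direction of this test is well understood.
Molchanov \cite{Mo} and Minami \cite{Mi} proved that localization
implies Poisson statistics. Germinet and Klopp \cite{GK} showed that
localized eigenvalues are approximately i.i.d., and computed their
spacings distribution. At large disorder, the density of this
distribution at $0$ is $\int_\R\nu^2$. Much less is known in the other
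direction. Germinet and Klein \cite{GKl04} characterized the localized
regime by slow transport, and \cite{ASFH} rules out fast power law decay
of averaged Green functions at mobility edges. Bulk universality for
weakly disordered finite systems is studied in \cite{DBU}. We know of no
earlier result that deduces localization from the statistics of the
eigenvalues, or that gives level repulsion at every energy outside
$\Sloc$.

We prove such a result. Minami's bound on the mean number of pairs of
eigenvalues in a very short interval has the right order in $\Sloc$
(Theorem~\ref{th:loc}), and it can be improved at every other energy
(Theorem~\ref{th:rep}). No intermediate behavior occurs at these scales
(Corollary~\ref{cor:01}). The same dichotomy can be read off a single
sample, from its avoided crossings (Theorem~\ref{th:cross}). The
improvement needs no information on the spectral type, so it applies at
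mobility edges and at quantum Hall transitions.

The spacings at which we prove repulsion are larger than any stretched
exponential in $L$, but far smaller than the mean spacing
$|\Lambda|^{-1}$. We do not prove Wigner--Dyson statistics, and we do not
exclude a Poisson limit on the scale $|\Lambda|^{-1}$ outside $\Sloc$.

Let us describe the method. Two very close eigenvalues near $E$ force
the Green function $G(x,y;E)$ to be very small once the potential is
resampled at $x$ and $y$. So we need a lower bound on $|G(x,y;E)|$ for
typical $x$ and $y$. The failure of localization gives much less: with
positive probability, \emph{some} distant pair has a Green function that
is not too small. We close this gap by treating $-\log|G(x,y;E)|$ as a
passage time. Up to logarithmic errors it is a distance, by a rank one
resonance computation of the kind used in \cite{AW}. A thick level set
of this distance is an insulating wall, and a commutator identity shows
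that it stays insulating when the potential is changed on both sides. A
long passage time therefore produces many disjoint reasons for one
event, and the van den Berg--Kesten--Reimer inequality \cite{BK,Re}
applies. From there we follow arguments of first passage percolation.
Our recursion on scales is modelled on that of Chayes \cite{Ch} for the
critical model. In the absolutely continuous spectrum we use the
steering argument of Cerf \cite{Ce}.

\section{The main results}
\label{sec:results}

\subsection{The random model}
\label{sec:model}
Let $d\geq1$ and $H_\omega=H_0+V_\omega$. The $\omega_x$ are i.i.d.\
with a bounded density $g$ supported in $[-M,M]$. The operator $H_0$ is
either $-\Delta$ or, if $d=2$, the Harper operator
\begin{equation*}
  (H_0u)(x)=u(x+e_1)+u(x-e_1)+e^{i\phi x_1}u(x+e_2)
  +e^{-i\phi x_1}u(x-e_2),\qquad\phi\in2\pi\mathbb Q .
\end{equation*}
In the second case we only consider sides $L$ with $\phi L\in2\pi\Z$.

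We write $|x|$ for the sup norm, $Q_r=\{x\in\Z^d;\ |x|\leq r\}$ and
$\partial Q_r=\{|x|=r\}$. The torus $\Lambda=\Z^d/L\Z^d$ carries the
variables $\omega_x$, $x\in(-L/2,L/2]^d$, and $H_\omega(\Lambda)$ is the
periodic operator. For a subset $D$ of $\Z^d$ or of $\Lambda$,
$H_\omega(D)$ is the compression to $\ell^2(D)$. We set
\begin{equation*}
  G_D(z)=(H_\omega(D)-z)^{-1},\qquad P_I=\car_I(H_\omega(\Lambda)),
  \qquad \Nn(I)=\tr P_I .
\end{equation*}
Almost surely and in mean, $\Nn(I)/|\Lambda|$ tends to
$N(I)=\int_I\nu(E)\,dE$. Unless stated otherwise, constants $C,c>0$
depend only on $d$ and $g$.

Let $\gamma$ be a translation of $\Lambda$ or a signed permutation of
the coordinates. Then $(H_0(\gamma x,\gamma y))_{x,y}$ is conjugate, by
a diagonal unitary, to $H_0$ or to $\overline{H_0}$. In the magnetic
case, this holds because all plaquettes carry the same flux $\pm\phi$
and all straight loops around the torus have trivial holonomy. Hence
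\begin{description}
\item[(Sym)] for real $E$, the joint law of $\|G_\Lambda(E)\|$ and
  $(|G_\Lambda(x,y;E)|)_{x,y}$ is invariant under every such $\gamma$.
\end{description}
We use three classical bounds, valid at all energies.
\begin{description}
\item[(W)] $\E[P_I(x,x)\mid\omega_u,\,u\neq x]\leq\|g\|_\infty|I|$, and
  likewise for $H_\omega(D)$. In particular
  $\P(\|G_D(E)\|\geq\lambda)\leq2\|g\|_\infty|D|/\lambda$.
\item[(M)] If $X\subset\Lambda$ has $n$ sites, then
  $\E[\det P_I|_X\mid\omega_u,\,u\notin X]\leq(\pi\|g\|_\infty|I|)^n$.
\item[(F)] $\E|G_D(x,y;z)|^{1/5}\leq C$ for all $D,x,y$ and $z\notin\R$.
\end{description}
These are spectral averaging \cite{We}, Minami's estimate
\cite{Mi,GV,BHS} and the a priori fractional moment bound
\cite{AM,ASFH}. For (M), the cited proofs bound $\det\im G_\Lambda(z)|_X$
by $(\pi\|g\|_\infty)^n$ after integrating over the variables in $X$
only. One then uses $P_I\leq|I|\im G_\Lambda(E+i|I|/2)$, with $E$ the
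midpoint of $I$. As $P_I$ is a projector,
\begin{equation}
  \label{eq:det}
  \binom{\Nn(I)}n=\sum_{\#X=n}\det P_I|_X,\qquad\text{so}\qquad
  \E\binom{\Nn(I)}n\leq\frac{(\pi\|g\|_\infty|I||\Lambda|)^n}{n!}.
\end{equation}

\subsection{The localized regime}
\label{sec:loc}
We say that $E\in\Sloc$ if
\begin{description}
\item[(Loc)] there are $\delta\in(0,1)$ and $\mu,C_E>0$ such that
  $\E|G_{Q_r}(0,u;z)|^{1/5}\leq C_Ee^{-\mu r}$ for all $r\geq1$,
  $u\in\partial Q_r$ and $|z-E|<\delta$.
\end{description}
This is the usual notion. It is equivalent to exponential decay of
fractional moments on $\Z^d$ and to the applicability of multiscale
analysis; see \cite{ASFH,GKl04} and the appendix of \cite{GK}. The set
$\Sloc$ is open. By a Neumann series, its complement lies in
$[-2d-M,2d+M]$. The only property of the complement that we use is the
following form of known finite volume criteria, proved in the appendix.
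\begin{Le}
  \label{le:crit}
  There are $c_0,r_0>0$ such that, for $E\notin\Sloc$ and $r\geq r_0$,
  \begin{equation*}
    \P\Bigl(\max_{x\in Q_r,\ u\in\partial Q_{3r}}
    |G_{Q_{3r}}(x,u;E)|>r^{-20d}\Bigr)\geq c_0 .
  \end{equation*}
\end{Le}
We let $\Sac$ be the set of $E$ such that
$\liminf_{\eta\downarrow0}\im G_{\Z^d}(0,0;E+i\eta)>0$ with positive
probability. It is an essential support of the absolutely continuous
spectrum.

\subsection{The local pair statistics}
\label{sec:pairs}
For a Poisson variable of mean $N(I)|\Lambda|$, the second factorial
moment is $(N(I)|\Lambda|)^2$. In the localized regime, this value is
correct down to exponentially short intervals.
\begin{Th}
  \label{th:loc}
  Let $E_0\in\Sloc$, and let $\delta$ be given by (Loc). There is
  $C(E_0)$ such that, for $L$ large and every interval
  $I\subset[E_0-\delta/2,E_0+\delta/2]$,
  \begin{equation*}
    \Bigl|\E\bigl[\Nn(I)(\Nn(I)-1)\bigr]-(N(I)|\Lambda|)^2\Bigr|
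    \leq C(E_0)\,(|I||\Lambda|)^2
    \Bigl(\frac{\log(L/|I|)}L\Bigr)^d .
  \end{equation*}
\end{Th}
\noindent This is a routine refinement of the arguments of \cite{Mi,GK}.
The error term has the form of the logarithmic repulsion predicted for
insulators \cite{SI}. Our main result concerns all the other energies.
\begin{Th}
  \label{th:rep}
  There is $C>0$ such that the following holds, with
  $\kappa_L=e^{C\sqrt{\log L}}$, for $L$ large. Let $I$ be an interval
  that contains an energy $E\notin\Sloc$ and satisfies
  $\log(1/|I|)\geq\kappa_L\log^2L$. Then
  \begin{equation}
    \label{eq:rep}
    \E\bigl[\Nn(I)(\Nn(I)-1)\bigr]\leq C\,(|I||\Lambda|)^2
    \exp\Bigl(-\sqrt{\log(1/|I|)/\kappa_L}\,\Bigr).
  \end{equation}
  If $E\in\Sac$, the same holds with $\kappa_L=C(E)\log L$, for
  $L\geq L_0(E)$.
\end{Th}
\noindent From now on $\kappa_L=e^{C\sqrt{\log L}}=L^{o(1)}$. We call a
sequence $(\eps_L)$ \emph{admissible} if
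\begin{equation*}
  \kappa_L^2\leq\log(1/\eps_L)=o(L).
\end{equation*}
For instance, $e^{-L^\xi}$ is admissible for every $\xi\in(0,1)$. The
two theorems immediately give a zero--one law.
\begin{Cor}
  \label{cor:01}
  Let $E\in\R$, let $(\eps_L)$ be admissible and set
  $I_L=[E-\eps_L/2,E+\eps_L/2]$. If $\liminf N(I_L)/\eps_L>0$, then
  \begin{equation*}
    \lim_{L\to\infty}
    \frac{\E[\Nn(I_L)(\Nn(I_L)-1)]}{(N(I_L)|\Lambda|)^2}=
    \begin{cases}1&\text{if }E\in\Sloc,\\0&\text{if }E\notin\Sloc.
    \end{cases}
  \end{equation*}
\end{Cor}
\noindent Suppose that $H_0=-\Delta$ and that $g$ is bounded below on
its support, an interval. Then $\nu$ is bounded below on compact subsets
of the interior of the spectrum \cite{HM}. So the corollary applies at
\emph{every} interior energy.
\begin{Rem}
  \label{rem:ex}
  Here are two situations in which there are energies outside $\Sloc$.
  Neither is used in the proofs.

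  For $d\geq3$ and a weak uniform potential, the preprint \cite{Op}
  proves that there is an interval of absolutely continuous spectrum,
  while the band edges are localized. Both values in
  Corollary~\ref{cor:01} then occur. This is a transition in the level
  statistics, on $\Z^d$, at fixed disorder.

  For the Harper operator with $M$ small, consider a band across which
  the Hall conductance changes. As the Hall conductance is constant on
  intervals of $\Sloc$ \cite{BES,AG}, this band contains an energy
  outside $\Sloc$, and~\eqref{eq:rep} holds there.
\end{Rem}

\subsection{The level spacings statistics}
\label{sec:spacings}
The next result contains Theorem~\ref{th:intro}. It needs no lower bound
on $\nu$.
\begin{Th}
  \label{th:spac}
  For every interval $J\subset\R$ and every admissible $(\eps_L)$,
  \begin{equation*}
    \lim_{L\to\infty}
    \frac{\E\,\#\{j;\ E_j\in J,\ E_{j+1}-E_j\leq\eps_L\}}
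    {\eps_L\,|\Lambda|^2}=\int_{J\cap\Sloc}\nu(E)^2\,dE .
  \end{equation*}
\end{Th}

\subsection{Avoided crossings}
\label{sec:cross}
Gaps as small as $\eps_L$ are rare for a given operator. They can be
typical in a one parameter family, where Poisson levels would cross.
Let $H^\tau=H_\omega(\Lambda)+\tau|\delta_0\rangle\langle\delta_0|$ for
$\tau\in\R$. For $J\subset\R$, let $\Gamma_L(J)$ be the infimum of the
lengths of the intervals that meet $J$ and contain two eigenvalues of
some $H^\tau$, counted with multiplicity.
\begin{Th}
  \label{th:cross}
  \begin{enumerate}
  \item There is $C>0$ such that, almost surely, for $L$ large,
    \begin{equation*}
      \Gamma_L(\R\setminus\Sloc)\geq\exp\bigl(-e^{C\sqrt{\log L}}\bigr).
    \end{equation*}
  \item If $J$ is an interval and $N(J\cap\Sloc)>0$, there is $c(J)>0$
    such that, almost surely, $\Gamma_L(J)\leq e^{-c(J)L}$ for $L$
    large.
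  \end{enumerate}
\end{Th}

\subsection{Outline of the article}
Section~\ref{sec:green} proves a lower bound on the Green function
outside the localized regime. Section~\ref{sec:stat} derives the
theorems above. The appendix contains the proof of Lemma~\ref{le:crit}.

\section{The Green function outside the localized regime}
\label{sec:green}
In this section, $E\in[-2d-M,2d+M]$ is fixed, $L$ is large and
\begin{equation*}
  \lambda\geq L^a,\qquad a=50d^2 .
\end{equation*}
We write $G=G_\Lambda(E)$ and $G_D=G_D(E)$. These inverses exist almost
surely, and a bound on $\|G\|$ includes the assertion that $G$ exists.
\begin{Pro}
  \label{pro:green}
  For $\kappa\geq1$, let $\mathcal Z(E,\lambda,\kappa)$ be the event
  that
  \begin{equation*}
    \|G\|\leq\lambda\qquad\text{and}\qquad
    \min_{x,y\in\Lambda}|G(x,y)|\geq\exp(-\kappa\log^2\lambda).
  \end{equation*}
  Then $\P(\mathcal Z(E,\lambda,\kappa))\geq1-\lambda^{-1/(8d)}$ in each
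  of the following cases:
  \begin{enumerate}
  \item $E\notin\Sloc$ and $\kappa=e^{C\sqrt{\log L}}$;
  \item $E\in\Sac$, $\kappa=C(E)\log L$ and $L\geq L_0(E)$.
  \end{enumerate}
\end{Pro}

\subsection{A passage time}
\begin{Le}
  \label{le:omega}
  Let $\Omega$ be the event that $\|G\|\leq\lambda$ and
  \begin{enumerate}
  \item $|G(x,z)|\geq\lambda^{-1}|G(x,y)|\,|G(y,z)|$ for all
    $x,y,z\in\Lambda$,
  \item $|G(x,y)|\geq\lambda^{-1}$ for all nearest neighbors $x,y$.
  \end{enumerate}
  Then $\P(\Omega)\geq1-\frac12\lambda^{-1/(8d)}$.
\end{Le}
\begin{proof}
  By (W), $\P(\|G\|>\lambda)\leq C|\Lambda|/\lambda$.

  For (1), condition on all variables except $\omega_y$, and extend
  $G_{\Lambda\setminus\{y\}}$ by zero. The Schur complement formula
  gives
  \begin{equation*}
    G(x,z)=G_{\Lambda\setminus\{y\}}(x,z)
    +\frac{\alpha_x\overline{\alpha_z}}t,\qquad t=\omega_y-\sigma,
  \end{equation*}
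  where the vector $\alpha$ and the real number $\sigma$ do not depend
  on $\omega_y$, and $\alpha_y=1$. If $\alpha_x\alpha_z=0$, there is
  nothing to prove. Otherwise
  \begin{equation*}
    \frac{G(x,z)}{G(x,y)G(y,z)}=t(1+\beta t),
  \end{equation*}
  with $\beta\in\mathbb C$ independent of $\omega_y$. Suppose that this
  has modulus less than $1/\lambda$. Either $|1+\beta t|\geq1/2$, and
  then $|t|<2/\lambda$; or $|\beta t|\geq1/2$, and then
  $|t+1/\beta|<2/\lambda$. So (1) fails for a given triple with
  probability at most $8\|g\|_\infty/\lambda$.

  For (2), let $U$ consist of the $2d-1$ neighbors of $x$ other than
  $y$, and let $X=U\cup\{x,y\}$. Then $G|_X=B^{-1}$, where the Schur
  complement $B$ is $\operatorname{diag}(\omega_u)_{u\in X}$ plus a
  matrix independent of these variables. As $x$ has no neighbor outside
  $X$, we have $B(x,y)=H_0(x,y)$, which has modulus $1$. By Cramer's
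  rule, $|G(x,y)|=|p|/|\det B|$, where $p$ is the minor of $B$ without
  row $y$ and column $x$. This minor is affine in each $\omega_u$,
  $u\in U$, and the coefficient of $\prod_{u\in U}\omega_u$ is
  $\pm B(x,y)$.

  For a polynomial $p$ in $m$ variables, affine in each and with top
  coefficient of modulus $1$, one has
  $\P(|p|<\eps^m)\leq2m\|g\|_\infty\eps$. Indeed, write
  $p=\omega_up_1+p_0$. If $|p_1|\geq\eps^{m-1}$, then $|p|<\eps^m$
  confines $\omega_u$ to an interval of length $2\eps$, and one
  concludes by induction. Moreover
  $\|B\|\leq C(1+\|G_{\Lambda\setminus X}\|)$, so
  $\P(|\det B|>\eps^{-2d-1})\leq C|\Lambda|\eps$ by (W). With
  $\eps=\lambda^{-1/(4d)}$, (2) fails for a given pair with probability
  at most $C|\Lambda|\eps$.

  Altogether
  $\P(\Omega^c)\leq C|\Lambda|^3\lambda^{-1}
  +C|\Lambda|^2\lambda^{-1/(4d)}$, which suffices as $\lambda\geq L^a$.
\end{proof}
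On $\Omega$, define
\begin{equation*}
  T(x,y)=1-\frac{\log|G(x,y)|}{\log\lambda},\qquad
  T(A,B)=\min_{x\in A,\,y\in B}T(x,y),\qquad
  D(r)=\max_{|x-y|\leq r}T(x,y).
\end{equation*}
The function $T$ is nonnegative and symmetric, and it satisfies
$T(x,z)\leq T(x,y)+T(y,z)$. It is at most $2$ on nearest neighbors.
Hence
\begin{equation}
  \label{eq:D}
  T(x,x)\leq4,\qquad D(1)\leq4d,\qquad D(mr)\leq mD(r)
  \quad\text{for integers }m,r\geq1 .
\end{equation}

\subsection{Walls and disjoint occurrence}
The next lemma is deterministic. It says that whether $S$ insulates $X$
from $Y$ is decided, up to a polynomial factor, by the potential on $S$.
\begin{Le}
  \label{le:wall}
  Let $\Lambda=X\cup S\cup Y$ be a partition. Let
  $\omega,\omega'\in[-M,M]^\Lambda$ agree on $S$, and suppose that their
  Green functions $G,G'$ exist. Then
  \begin{equation*}
    \|\car_XG'\car_Y\|\leq(1+2M\|G'\|)^2\,\|\car_XG\car_Y\| .
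  \end{equation*}
\end{Le}
\begin{proof}
  Let $F,F'$ be the compressions of $G,G'$ to $\ell^2(X\cup Y)$. The
  operator $W=V_{\omega'}-V_\omega$ is supported in $X\cup Y$, so the
  resolvent identities give $F'=F-F'WF=F-FWF'$. Thus
  \begin{equation*}
    F'(1+WF)=F,\qquad(1+WF)(1-WF')=1 .
  \end{equation*}
  Commute the first identity with $\car_X$, which commutes with $W$, and
  multiply on the right by $1-WF'$. This yields
  \begin{equation*}
    [\car_X,F']=(1-F'W)\,[\car_X,F]\,(1-WF').
  \end{equation*}
  As $F$ is self-adjoint, $\|[\car_X,F]\|=\|\car_XG\car_Y\|$, and
  similarly for $F'$.
\end{proof}
Say that $S\subset\Lambda$ \emph{certifies} a Borel set
$\mathcal B\subset[-M,M]^\Lambda$ at $\omega$ if every $\omega'$ that
agrees with $\omega$ on $S$ lies in $\mathcal B$. The van den
Berg--Kesten--Reimer inequality states that, with probability at most
$\P(\mathcal B)^k$, there are $k$ pairwise disjoint sets that certify
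$\mathcal B$. No monotonicity is required. See \cite{Re} and, for $k$
events and continuous product measures, \cite[Section~6]{AGH}.

For nonempty $A,B\subset\Lambda$, consider the event
\begin{equation*}
  \mathcal C(A,B)=\bigl\{\|G\|\leq\lambda\text{ and }
  |G(x,y)|\geq\lambda^{-1}\text{ for some }x\in A,\ y\in B\bigr\}.
\end{equation*}
\begin{Le}
  \label{le:bk}
  For every integer $k\geq1$,
  \begin{equation*}
    \P\bigl(\Omega\cap\{T(A,B)>6(k+1)\}\bigr)
    \leq\bigl(1-\P(\mathcal C(A,B))\bigr)^k .
  \end{equation*}
\end{Le}
\begin{proof}
  Let $\omega$ belong to the event on the left. For $1\leq j\leq k$, set
  \begin{equation*}
    X_j=\{u;\ T(A,u)\leq6j\},\quad Y_j=\{u;\ T(A,u)>6(j+1)\},\quad
    S_j=\Lambda\setminus(X_j\cup Y_j).
  \end{equation*}
  The sets $S_j$ are pairwise disjoint, $B\subset Y_j$, and
  $A\subset X_j$ by~\eqref{eq:D}. For $u\in X_j$ and $v\in Y_j$, the
  triangle inequality gives $T(u,v)>6$, that is,
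  $|G(u,v)|<\lambda^{-5}$. Hence
  $\|\car_{X_j}G\car_{Y_j}\|\leq|\Lambda|\lambda^{-5}$.

  Let $\omega'$ agree with $\omega$ on $S_j$ and satisfy
  $\|G'\|\leq\lambda$. By Lemma~\ref{le:wall}, for $x\in A$ and
  $y\in B$,
  \begin{equation*}
    |G'(x,y)|\leq(1+2M\lambda)^2|\Lambda|\lambda^{-5}<\lambda^{-1}.
  \end{equation*}
  So each $S_j$ certifies the complement of $\mathcal C(A,B)$ at
  $\omega$.
\end{proof}

\subsection{Connections on the torus}
We now bound $\P(\mathcal C(A,B))$ from below. The first step passes
from a cube to the torus.
\begin{Le}
  \label{le:transfer}
  Let $Q=Q_R\subset\Lambda$ with $R\leq L/3$, and let
  $x+Q_{n+1}\subset Q$. Suppose that $G$ exists, that
  $\|G_Q\|\leq\lambda^{1/2}$, and that $|G_Q(x,u)|\geq L^{-20d}$ for some
  $u\in\partial Q$. Then $|G(x,y)|\geq\lambda^{-1}$ for some $y$ with
  $|y-x|\in\{n,n+1\}$.
\end{Le}
\begin{proof}
  Let $\psi=G\delta_x$ and $\chi=\car_{x+Q_n}$. Then
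  $(H_\omega(Q)-E)\chi\psi=\delta_x+[H_0,\chi]\psi$. Apply $G_Q$ and
  evaluate at $u$, where $\chi$ vanishes. We get
  \begin{equation*}
    L^{-20d}\leq\|G_Q\|\,\|[H_0,\chi]\psi\|\leq
    4d\,\lambda^{1/2}|\Lambda|^{1/2}\max_{|y-x|\in\{n,n+1\}}|\psi(y)| .
  \end{equation*}
  The claim follows since $\lambda^{1/2}\geq L^{25d}$.
\end{proof}
\begin{Le}
  \label{le:box}
  Let $E\notin\Sloc$. For all integers $1\leq r\leq n\leq L/10$, there
  is $v=v(r,n)\in\Z^d$ such that $\bigl||v|-n\bigr|\leq2r+1$ and
  $\P(\mathcal C(Q_r,v+Q_r))\geq c\,(r/n)^{2d}$.
\end{Le}
\begin{proof}
  Let $R=\max(n,\lceil r_0\rceil)$. Combine Lemma~\ref{le:crit} at scale
  $R$, (W), and Lemma~\ref{le:transfer} for $Q=Q_{3R}$. With probability
  at least $c_0/2$, we have $\|G\|\leq\lambda$ and there are
  $x,y\in Q_{3R}$ with $|x-y|\in\{n,n+1\}$ and
  $|G(x,y)|\geq\lambda^{-1}$. These points are within distance $r$ of
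  points $x',y'\in r\Z^d\cap Q_{3R}$, and there are at most
  $(7R/r)^{2d}$ such pairs. So some pair with
  $\bigl||y'-x'|-n\bigr|\leq2r+1$ satisfies
  \begin{equation*}
    \P(\mathcal C(x'+Q_r,y'+Q_r))\geq\tfrac12c_0\,(7R/r)^{-2d}.
  \end{equation*}
  Take $v=y'-x'$ and use (Sym).
\end{proof}
In the absolutely continuous spectrum, one can start from a single site.
Let
\begin{equation*}
  F_n=\{y\in\Z^d;\ y_1\in\{n,n+1\},\ 0\leq y_i\leq y_1
  \text{ for all }i\}.
\end{equation*}
\begin{Le}
  \label{le:ac}
  Let $E\in\Sac$. There is $c(E)>0$ such that
  $\P(\mathcal C(\{0\},F_n))\geq c(E)$ for $L\geq L_0(E)$ and
  $1\leq n\leq L/10$.
\end{Le}
\begin{proof}
  Let $z=E+i\eta$, $G_\infty=G_{\Z^d}(z)$ and
  $Q=Q_{\lfloor L/5\rfloor}$. By Fatou's lemma, there is $b=b(E)>0$ such
  that $\P(\im G_\infty(0,0)\geq b)\geq b$ for all small $\eta$. Fix
  such an $\eta\leq L^{-32d}$. By (W) and (F), for $L$ large, the
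  following hold together with probability at least $b/2$:
  \begin{equation*}
    \im G_\infty(0,0)\geq b,\quad\|G\|\leq\lambda,\quad
    \|G_Q\|\leq L^{6d},\quad\max_{u'\in Q_L}|G_\infty(u',0)|\leq L^{6d}.
  \end{equation*}
  On this event, $\|G_Q(z)-G_Q\|\leq L^{-20d}$. As $G_Q(0,0)$ is real,
  the identity
  \begin{equation*}
    G_\infty(0,0)=G_Q(0,0;z)-\sum_{u\in Q,\ u'\notin Q}
    G_Q(0,u;z)H_0(u,u')G_\infty(u',0)
  \end{equation*}
  gives $u\in\partial Q$ with $|G_Q(0,u;z)|\geq L^{-8d}$. So
  $|G_Q(0,u)|\geq L^{-20d}$. By Lemma~\ref{le:transfer},
  $|G(0,y)|\geq\lambda^{-1}$ for some $y$ with $|y|\in\{n,n+1\}$. This
  shell is covered by the images of $F_n$ under the $2^dd!$ signed
  permutations, and we conclude by (Sym).
\end{proof}

\subsection{The proof of Proposition~\ref{pro:green}}
Let $L_1=\lfloor L/10\rfloor$. By~\eqref{eq:D}, $\max T\leq6D(L_1)$ on
$\Omega$. Also $|G|=\lambda^{1-T}$. By Lemma~\ref{le:omega}, it thus
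suffices to prove that $6D(L_1)\leq\kappa\log\lambda$ on $\Omega$,
outside an event of probability at most $CL^{d+2}/\lambda$. Below,
$\gamma$ ranges over the signed permutations.

\smallskip\noindent\emph{Case (1).} Let
$K=\lceil e^{\sqrt{\log L}}\rceil$. With $c$ as in Lemma~\ref{le:box},
let $k=\lceil c^{-1}K^{2d}\log\lambda\rceil$ and $k'=6(k+1)$. Apply
Lemmas~\ref{le:bk} and~\ref{le:box}, (Sym) and a union bound. Outside an
event of probability at most $CL^{d+2}/\lambda$, every
$\omega\in\Omega$ satisfies
\begin{equation*}
  T(x+Q_r,\ x+\gamma v(r,n)+Q_r)\leq k'
\end{equation*}
for all $x$, all $\gamma$ and all $1\leq r\leq n\leq\min(Kr,L_1)$. Fix
such an $\omega$. With $v=v(r,n)$, we have
$T(x,x+\gamma v)\leq k'+2D(r)$. Each vector $\pm2|v|e_i$ is a sum
$\gamma v+\gamma'v$: move a largest coordinate of $v$ to position $i$,
and give opposite signs to the other coordinates. Hence
\begin{equation}
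  \label{eq:axis}
  T(x,x\pm2|v(r,n)|e_i)\leq2k'+4D(r).
\end{equation}

Now let $w\in\Z^d$ with $|w|\leq\min(Kr,L_1)$. For each $i$ with
$|w_i|\geq2r$, choose $n=\lfloor|w_i|/2\rfloor$. Then $2|v(r,n)|$
differs from $|w_i|$ by at most $4r+3\leq7r$. So $w$ is the sum of at
most $d$ displacements as in~\eqref{eq:axis} and of a remainder of norm
at most $7r$. Using~\eqref{eq:D}, we obtain
\begin{equation*}
  D(\min(Kr,L_1))\leq2dk'+(4d+7)D(r),\qquad1\leq r\leq L_1 .
\end{equation*}
Starting from $r=1$, we reach $L_1$ in at most
$\lceil\sqrt{\log L}\,\rceil$ steps. Therefore
\begin{equation*}
  6D(L_1)\leq C(4d+7)^{\sqrt{\log L}}\,k'
  \leq e^{C\sqrt{\log L}}\log\lambda .
\end{equation*}

\noindent\emph{Case (2).} Let $k=\lceil c(E)^{-1}\log\lambda\rceil$ and
$k'=6(k+1)$. By Lemmas~\ref{le:bk} and~\ref{le:ac} and (Sym), we may
assume in the same way that $T(x,x+\gamma F_n)\leq k'$ for all $x$, all
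$\gamma$ and all $1\leq n\leq L_1$.

Let $4\leq m\leq L_1$, $n=\lfloor m/2\rfloor$ and $|w|\leq m$. Suppose
that $|w_i|>n+1$ for some $i$. Choose $\gamma$ so that the points of
$\gamma F_n$ have their largest coordinate in position $i$ and have the
same signs as $w$. There is $y\in\gamma F_n$ with $T(x,x+y)\leq k'$, and
it satisfies
\begin{equation*}
  |w_i-y_i|\leq n+1,\qquad|w_j-y_j|\leq\max(|w_j|,n+1)
  \quad\text{for }j\neq i .
\end{equation*}
Replace $(x,w)$ by $(x+y,w-y)$. After at most $d$ such steps, the
remaining displacement has norm at most $n+1\leq3m/4$. Thus
$D(m)\leq dk'+D(\lfloor3m/4\rfloor)$, and
$6D(L_1)\leq C(E)\log L\,\log\lambda$.\qed

\section{The spectral statistics}
\label{sec:stat}

\subsection{The proof of Theorem~\ref{th:rep}}
The link between close eigenvalues and the Green function is the
following.
\begin{Le}
  \label{le:quasi}
  Let $\kappa\geq1$, $\lambda\geq L^a$ and
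  $\eta\leq\exp(-2\kappa\log^2\lambda)$. Suppose that some unit vector
  $\psi$ satisfies $\psi(y)=0$ and
  $\|(H_\omega(\Lambda)-E)\psi\|\leq\eta$. If $\omega'$ agrees with
  $\omega$ outside $\{x,y\}$, then
  $\omega'\notin\mathcal Z(E,\lambda,\kappa)$.
\end{Le}
\begin{proof}
  Assume that $\|G'\|\leq\lambda$, where $G'$ is the Green function of
  $\omega'$. As $\psi(y)=0$, we have
  $(H_{\omega'}(\Lambda)-E)\psi=\varrho+b\,\delta_x$ with
  $\|\varrho\|\leq\eta$ and $b\in\mathbb C$. So
  $\psi=G'\varrho+b\,G'\delta_x$. Taking norms gives
  $1\leq\lambda\eta+|b|\lambda$, whence $|b|\geq1/(2\lambda)$.
  Evaluating at $y$ gives $|b|\,|G'(y,x)|\leq\lambda\eta$. Hence
  $|G'(y,x)|\leq2\lambda^2\eta<\exp(-\kappa\log^2\lambda)$.
\end{proof}
Let $E\in I$ and $\kappa$ be as in either case of
Proposition~\ref{pro:green}, and set $\kappa_L=2a^2\kappa$. In case (1),
we enlarge $\kappa_L$ to put it in the form $e^{C\sqrt{\log L}}$. Define
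$\lambda$ by
\begin{equation*}
  2\kappa\log^2\lambda=\log(1/|I|).
\end{equation*}
The assumption on $|I|$ gives $\lambda\geq L^a$. Write
$\mathcal Z=\mathcal Z(E,\lambda,\kappa)$.

Fix $x\neq y$. Let $\omega'$ be obtained from $\omega$ by replacing
$\omega_x$ and $\omega_y$ with independent copies. If
$\det P_I|_{\{x,y\}}\neq0$, then $P_I$ has rank at least $2$. Its range
then contains a unit vector $\psi$ with $\psi(y)=0$, and
$\|(H_\omega(\Lambda)-E)\psi\|\leq|I|$. By Lemma~\ref{le:quasi},
$\omega'\notin\mathcal Z$. The configuration $\omega'$ is independent of
$(\omega_x,\omega_y)$ and has the same law as $\omega$. Integrating
first over $\omega_x$ and $\omega_y$, (M) and
Proposition~\ref{pro:green} yield
\begin{equation*}
  \E\det P_I|_{\{x,y\}}
  =\E\bigl[\det P_I|_{\{x,y\}}\,\car_{\omega'\notin\mathcal Z}\bigr]
  \leq(\pi\|g\|_\infty|I|)^2\lambda^{-1/(8d)} .
\end{equation*}
Sum over $x\neq y$ and use~\eqref{eq:det}. As $a\geq8d$, we have
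$(\log\lambda)/(8d)\geq\sqrt{\log(1/|I|)/\kappa_L}$. This
proves~\eqref{eq:rep}.\qed

\subsection{The proof of Theorem~\ref{th:loc}}
\label{sec:proofloc}
Here constants may depend on $E_0$. Let
$I\subset[E_0-\delta/2,E_0+\delta/2]$ and $1\leq\ell\leq L/5$. Let
$P_I^x=\car_I(H_\omega(x+Q_\ell))$, extended by zero. We claim that, with
$\mu'=\mu/4$,
\begin{equation}
  \label{eq:local}
  \E|P_I(x,y)-P_I^x(x,y)|\leq Ce^{-\mu'\ell}
  \qquad\text{for all }x,y\in\Lambda .
\end{equation}
Let $z$ lie on the circle with diameter $I$. The resolvent identity
gives
\begin{equation*}
  \begin{split}
    \Phi(z)&:=G_\Lambda(x,y;z)-G_{x+Q_\ell}(x,y;z)\\
    &=-\sum_{u\in x+Q_\ell,\ u'\notin x+Q_\ell}
    G_{x+Q_\ell}(x,u;z)H_0(u,u')G_\Lambda(u',y;z).
  \end{split}
\end{equation*}
By (Loc), (F) and the Cauchy--Schwarz inequality,
$\E|\Phi(z)|^{1/10}\leq Ce^{-\mu'\ell}$. As $|\Phi(z)|\leq2/|\im z|$,
this gives $\E|\Phi(z)|\leq C|\im z|^{-9/10}e^{-\mu'\ell}$. Almost surely
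the endpoints of $I$ are not eigenvalues, so integrating over the circle
proves~\eqref{eq:local}.

Take $y=x$, average over $x$ and let $L\to\infty$. We find
$|N(I)-\E P_I^0(0,0)|\leq Ce^{-\mu'\ell}$. If $|x-y|>2\ell$, then
$P_I^x(x,y)=0$, and $P_I^x(x,x)$ and $P_I^y(y,y)$ are independent copies
of $P_I^0(0,0)$. All matrix elements of projectors are bounded by $1$.
So, for such pairs,
\begin{equation*}
  \bigl|\E\det P_I|_{\{x,y\}}-N(I)^2\bigr|\leq Ce^{-\mu'\ell}.
\end{equation*}
For the remaining pairs, both terms are at most $C|I|^2$, by (M) and
(W). By~\eqref{eq:det},
\begin{equation*}
  \Bigl|\E\bigl[\Nn(I)(\Nn(I)-1)\bigr]-(N(I)|\Lambda|)^2\Bigr|
  \leq C|\Lambda|\ell^d|I|^2+C|\Lambda|^2e^{-\mu'\ell}.
\end{equation*}
Choose $\ell=\lceil\log(L^d|I|^{-2})/\mu'\rceil$. If this exceeds $L/5$,
the theorem already follows from (W) and~\eqref{eq:det}.\qed

\subsection{The proof of Theorem~\ref{th:spac}}
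The spectrum is bounded, so we may assume that $J$ is bounded. Let
$A=\int_{J\cap\Sloc}\nu^2$ and
\begin{equation*}
  S(\eps)=\E\,\#\{i<j;\ E_i\in J,\ E_j-E_i\leq\eps\},\qquad
  F(\eps)=\int_J\E\binom{\Nn([E,E+\eps])}2\,dE .
\end{equation*}
Fix $u>0$, take $\eps=u\eps_L$, and divide the integrand of $F$ by
$(\eps_L|\Lambda|)^2$. The quotient is bounded, by~\eqref{eq:det}. For
$E\notin\Sloc$, it tends to $0$ by Theorem~\ref{th:rep}. For almost
every $E\in\Sloc$, it tends to $u^2\nu(E)^2/2$ by Theorem~\ref{th:loc}
and Lebesgue's differentiation theorem. Hence
\begin{equation}
  \label{eq:F}
  F(u\eps_L)/(\eps_L|\Lambda|)^2\to u^2A/2 .
\end{equation}

A pair $i<j$ with $E_j-E_i\leq\eps$ contributes the length of
$J\cap[E_j-\eps,E_i]$ to the integral. This length is
$(\eps-(E_j-E_i))\car_J(E_i)$, unless both eigenvalues are within $\eps$
of an endpoint of $J$. So, by~\eqref{eq:det},
\begin{equation*}
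  F(\eps)=\int_0^\eps S(s)\,ds+O(\eps^3|\Lambda|^2).
\end{equation*}
The function $S$ is nondecreasing. Comparing $u=1$ with $u=1\pm h$
in~\eqref{eq:F} and letting $h\to0$ gives
$S(\eps_L)/(\eps_L|\Lambda|^2)\to A$.

Finally, a pair with $j\geq i+2$ yields three eigenvalues in one of
$O(1/\eps_L)$ fixed intervals of length $2\eps_L$. By~\eqref{eq:det},
the mean number of such pairs is
$O(\eps_L^2|\Lambda|^3)=o(\eps_L|\Lambda|^2)$.\qed

\subsection{The proof of Theorem~\ref{th:cross}}
(1) Take $\kappa$ from case (1) of Proposition~\ref{pro:green}, and set
$\lambda=L^a$ and $\eta=\exp(-2\kappa\log^2\lambda)$. Choose at most
$C/\eta$ energies $E\notin\Sloc$ so that every point outside $\Sloc$ is
within $\eta/2$ of one of them.

Suppose that $\Gamma_L(\R\setminus\Sloc)<\eta/2$. For one of these
energies, some $H^\tau$ then has two eigenvalues in $I=[E-\eta,E+\eta]$.
The corresponding spectral subspace contains a unit vector $\psi$ with
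$\psi(0)=0$. As $H^\tau\psi=H_\omega(\Lambda)\psi$, we have
$\|(H_\omega(\Lambda)-E)\psi\|\leq\eta$. In particular $\tr P_I\geq1$.
Let $\omega^x$ be $\omega$ with the variable $\omega_x$ resampled. By
Lemma~\ref{le:quasi}, $\omega^x\notin\mathcal Z(E,\lambda,\kappa)$ for
every $x$. By (W), for a given $E$ all this has probability at most
\begin{equation*}
  \sum_{x\in\Lambda}\E\bigl[P_I(x,x)\,
  \car_{\omega^x\notin\mathcal Z(E,\lambda,\kappa)}\bigr]
  \leq2\|g\|_\infty\,\eta\,|\Lambda|\,\lambda^{-1/(8d)}
  \leq C\eta L^{-2}.
\end{equation*}
Sum over $E$ and apply the Borel--Cantelli lemma.

(2) Pick $E_0\in\Sloc$ and an interval
$J'\subset J\cap[E_0-\delta/2,E_0+\delta/2]$ with $N(J')>0$. Let
$\ell=\lfloor\beta L\rfloor$, where $0<\beta\leq1/5$ and
$(3\beta)^d\leq N(J')/4$. Almost surely, for $L$ large,
$\tr P_{J'}\geq\frac34N(J')|\Lambda|$. So some $x$ with $|x|>\ell$ has
$P_{J'}(x,x)\geq N(J')/2$.

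Split $J'$ into $m=\lceil e^{\mu'\ell/4}\rceil$ intervals of equal
length. One of them, $I$, has $P_I(x,x)\geq N(J')/(2m)$. Apply
\eqref{eq:local}, Markov's inequality and the Borel--Cantelli lemma to
all these intervals and all $|x|>\ell$. Almost surely, for $L$ large, we
also have $|P_I(x,0)|\leq e^{-\mu'\ell/2}$.

Let $E\in I$. Remove the component at $0$ from $P_I\delta_x$ and
normalize. This gives a unit vector $\psi$ with $\psi(0)=0$ and
$\|(H_\omega(\Lambda)-E)\psi\|\leq\eps:=e^{-cL}$, for some $c=c(J)>0$.
So every $H^\tau$ has an eigenvalue in $[E-\eps,E+\eps]$. Choose
$E'\in(E+\eps,E+2\eps)$ that is neither a pole nor a zero of
$G_\Lambda(0,0;\cdot)$. For $\tau=-1/G_\Lambda(0,0;E')$, the energy $E'$
is another eigenvalue of $H^\tau$. Hence $\Gamma_L(J)\leq3\eps$.\qed

\section{Appendix}
\label{sec:app}
\subsection{The proof of Lemma~\ref{le:crit}}
We combine the first step of the bootstrap multiscale analysis of
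Germinet and Klein \cite{GKl01} with the following criterion
\cite[Theorem~1.2 and Section~3]{ASFH}. It applies to bounded, compactly
supported densities with the exponent $1/5$, also in a magnetic field.
There is $C_1$ such that, if
\begin{equation}
  \label{eq:asfh}
  C_1\rho^{3(d-1)}\max_{u\in\partial Q_\rho}
  \E|G_{Q_\rho}(0,u;z)|^{1/5}\leq\tfrac12
\end{equation}
for some $\rho\geq1$, then
$\E|G_{Q_r}(0,u;z)|^{1/5}\leq C'e^{-\mu r}$ for all $r\geq1$ and
$u\in\partial Q_r$. The constants $C'$ and $\mu>0$ are uniform over the
$z$ satisfying~\eqref{eq:asfh}.

Fix $E$ and set $\theta=20d$. Call the cube $y+Q_{3r}$ \emph{bad} if
$|G_{y+Q_{3r}}(x,u;E)|>r^{-\theta}$ for some $x\in y+Q_r$ and
$u\in y+\partial Q_{3r}$. Let $p(r)$ be the probability of this event.
We show that $E\in\Sloc$ as soon as $p(r)<c_0$ for one $r\geq r_0$.

Let $R=40r$. Suppose that $\|G_{Q_{3R}}(E)\|\leq R^{\theta/2}$, and that
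no two disjoint cubes $y+Q_{3r}$ with $y\in r\Z^d\cap Q_{3R}$ are both
bad. The centers of the bad cubes then lie within distance $6r$ of a
single point. For $u\in\partial Q_{3R}$, let
\begin{equation*}
  \psi=G_{Q_{3R}}(E)\delta_u,\qquad m(n)=\max_{Q_n}|\psi|,\qquad
  n_j=R+5rj\quad(0\leq j\leq15).
\end{equation*}
Consider the fifteen shells $\{x;\ |x|\in\{n_j,n_j+1\}\}$,
$0\leq j\leq14$. All but at most three of them are covered by sets
$y+Q_r$ such that $y+Q_{3r}$ is not bad and
$y+Q_{3r+1}\subset Q_{n_{j+1}}$. On such a shell, the resolvent identity
gives $|\psi|\leq Cr^{d-\theta}m(n_{j+1})$. With
$\chi=\car_{Q_{n_j}}$, we also have
$\chi\psi=G_{Q_{3R}}(E)[H_0,\chi]\psi$, and the right side only involves
the values of $\psi$ on the shell. So, for at least twelve values of $j$
and for $r_0$ large,
\begin{equation*}
  m(n_j)\leq CR^{2d-\theta/2}m(n_{j+1})\leq R^{-\theta/4}m(n_{j+1}).
\end{equation*}
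As $m$ is nondecreasing and bounded by $R^{\theta/2}$, we get
$m(R)\leq R^{-\theta}$. Thus $Q_{3R}$ is not bad.

By independence and (W), with $A=241^{2d}$ and $q=9d-1$,
\begin{equation*}
  p(40r)\leq A\,p(r)^2+(40r)^{-q},\qquad r\geq r_0 .
\end{equation*}
Set $c_0=40^{-q}/(2A)$ and $r_k=40^kr$ for $k\geq1$. If $r_0$ is large
and $p(r)<c_0$, induction gives $p(r_k)<c_0$ and
$r_{k+1}^qp(r_{k+1})\leq\frac12r_k^qp(r_k)+1$. Hence
$p(r_k)=O(r_k^{-q})$.

By (W), $\E\|G_Q(z)\|^{2/5}\leq C|Q|^{2/5}$ for every cube $Q$ and every
$z$. The Cauchy--Schwarz inequality then gives, for $\rho=3r_k$ and
$u\in\partial Q_\rho$,
\begin{equation*}
  \E|G_{Q_\rho}(0,u;E)|^{1/5}\leq r_k^{-4d}+Cr_k^{d/5}\,p(r_k)^{1/2}
  =o(\rho^{-3d}).
\end{equation*}
The same moment bound and the resolvent identity show that
$\E|G_{Q_\rho}(0,u;z)|^{1/5}$ is continuous in $z$. So, for some large
$k$,~\eqref{eq:asfh} holds in a complex neighborhood of $E$. This is
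(Loc).\qed

\end{document}
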